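\documentclass[12pt]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{orga}{Organization}

\newcommand{\MA}{\mathrm{MA}}
\newcommand{\DuH}{\mathrm{DH}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E^1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

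\begin{document}

\title[Weighted CSCK metrics beyond positive soliton weights]
{Weighted constant scalar curvature K\"ahler metrics beyond the positivity of the soliton weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a Fano manifold, the existence of a weighted constant scalar curvature K\"ahler metric in the anticanonical class is known to be equivalent to that of an associated soliton, provided the soliton weight is positive.
We extend this correspondence, in the form of a stability criterion, to an explicit open set of weights containing every nonzero nonnegative weight, and to all polarizations $-(K_X+\Theta)$ with $\Theta$ effective.
In this range, existence is equivalent to K-polystability, to K-polystability for special test configurations, and to an inequality on single valuations.
In particular, the Yau--Tian--Donaldson conjecture holds in its original form for an $n$-dimensional polarized manifold $(X,L)$ of average scalar curvature $\bar S$ whenever $-K_X-\frac{\bar S}{n+1}L$ is big.
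We show that the restriction on the weight cannot be dropped.
Finally, we prove that the blow-up of $\PP^3$ along a smooth plane cubic, which has no Mabuchi soliton, admits an extremal metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lahdili's weighted constant scalar curvature K\"ahler (CSCK) metrics \cite{Lah19} are defined as follows in the polarized case.
Let $X$ be a smooth complex projective variety of dimension $n$ with an ample $\Q$-line bundle $L$.
Fix a maximal compact torus $T$ of the reduced automorphism group, with Lie algebra $\mathfrak t$, and a lift of its action to $L$.
Let $P\subset\mathfrak t^*$ be the moment polytope and $\DuH$ the Duistermaat--Heckman probability measure. We abbreviate $\int_Pf\,d\DuH$ to $\int f$.
Given $v,w\in C^\infty(P)$ with $v>0$, a $T$-invariant K\"ahler metric $\omega\in2\pi c_1(L)$ is \emph{$(v,w)$-CSCK} if
\[
S_v(\omega)=w(m_\omega).
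\]
Here $m_\omega$ is the moment map and $S_v$ is the weighted scalar curvature in the convention of \cite{Nak26}, so that $S_1(\omega)=\operatorname{tr}_\omega\mathrm{Ric}(\omega)$.
We always assume that $\int v=1$ and that $S_v(\omega)-w(m_\omega)$ has mean zero for $v(m_\omega)\omega^n$.

Suppose that $X$ is Fano and $L=-K_X$, with the natural lift of the action.
For a positive weight $g$, a $g$-soliton is a solution of $\mathrm{Ric}(\omega)-\omega=\sqrt{-1}\partial\bar\partial\log g(m_\omega)$.
Nakamura attached to $(v,w)$ the weight
\begin{equation}\label{eq:g}
g=g(v,w):=(n+1)v+\langle v',x\rangle-vw
\end{equation}
and proved the following theorem. According to \cite{Nak26}, it was found independently by Apostolov--Lahdili--Nitta. The case of extremal metrics and Mabuchi solitons is due to \cite{ALN25,HN24}.

\begin{theorem}[\cite{Nak26}]\label{thm:known}
Let $X$ be Fano and assume $g(v,w)>0$ on $P$. Then $2\pi c_1(X)$ contains a $(v,w)$-CSCK metric if and only if it contains a $g(v,w)$-soliton.
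\end{theorem}

The existence of a $g$-soliton is decided by special test configurations, or by single valuations \cite{HL23,BLXZ23}. Theorem \ref{thm:known} therefore extends to weighted CSCK metrics the criteria of Li--Xu \cite{LX14} and Fujita--Li \cite{Fuj19,Li17}.
Outside its hypotheses, the general criteria \cite{BJ25,Tru26,JP26} require either a uniform bound over all test configurations or positivity on their metric completion. K-polystability alone is not sufficient in general \cite{Liu26}, and single valuations are not expected to be (see \cite{DL23} and the introduction of \cite{BJ25}).

A smooth $g$-soliton cannot exist if $g$ vanishes somewhere, but its stability condition still makes sense. We show that this condition continues to govern the $(v,w)$-CSCK equation past the positivity threshold, and away from the anticanonical class.

\subsection{An existence criterion for admissible weights}
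From now on we assume that
\begin{equation}\label{eq:L}
L=-(K_X+\Theta),\qquad \Theta\text{ an effective $T$-invariant $\Q$-divisor}.
\end{equation}
We linearize $L$ by the natural lift to $K_X$ and the lift to $\mathcal O(\Theta)$ fixing the canonical section, and we define $g$ by \eqref{eq:g}.
If $-K_X$ is big, every polarization has a multiple of the form \eqref{eq:L}.
The divisor $\Theta$ is only auxiliary: its singularities are arbitrary, and the metrics we look for are smooth.
For $b\in\mathfrak t^*$ and $\rho\in C^\infty(P)$ put
\[
\cT_b\rho:=(n+1)\rho+\langle\rho',x-b\rangle .
\]

\begin{definition}\label{def:adm}
The weight $g$ is \emph{$v$-admissible} if there are a smooth function $\rho\geq0$ and a continuous function $\kappa\geq0$ with $\int\kappa=1$ such that
\begin{equation}\label{eq:adm}
g>\cT_b\rho+\tau\kappa\quad\text{on }P,\qquad\text{where }\ b:=\int x\kappa,\quad \tau:=\max_P\frac{\rho}{v}-\int\rho\geq0 .
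\end{equation}
\end{definition}

The choice $\rho=0$ gives the hypothesis of Theorem \ref{thm:known}.
Admissibility is open in the uniform norm, and every $g\geq0$ with $g\not\equiv0$ is $v$-admissible for all $v$ (Lemma \ref{lem:adm}). Admissible weights can thus change sign.

Let $M$ be the non-Archimedean $(v,w)$-Mabuchi functional. We call $(X,L)$ \emph{$(v,w)$-K-polystable} if $M\geq0$ on all $T_\C$-equivariant ample test configurations, with equality only for products.
Let $\cV$ be the set of $T_\C$-invariant valuations with finite log discrepancy $A_X$. It contains the valuations $\wt_\xi$ induced by $\xi\in\mathfrak t$, the trivial one being $\wt_0$.
Each $u\in\cV$ has a potential $\phi_u$, and we set $\beta(u):=M(\phi_u)$; see Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $L$ be as in \eqref{eq:L}, and assume that $g(v,w)$ is $v$-admissible. Then the following conditions are equivalent.
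\begin{enumerate}
\item There is a $T$-invariant $(v,w)$-CSCK metric in $2\pi c_1(L)$.
\item $(X,L)$ is $(v,w)$-K-polystable.
\item The pair $(X,\Theta)$ is klt, and $M\geq0$ on its $T_\C$-equivariant special test configurations, with equality only for products.
\item $\beta(u)\geq0$ for all $u\in\cV$, with equality only if $u=\wt_\xi$ for some $\xi\in\mathfrak t$.
\end{enumerate}
\end{theorem}

When $\Theta=0$ we have $\beta=A_X-S_g$, where $S_g$ is the $g$-weighted expected vanishing order. This is the invariant of the $g$-soliton problem, and it does not involve $v$. We obtain the following extension of Theorem \ref{thm:known}.

\begin{corollary}\label{cor:fano}
Let $X$ be Fano, and let $g=g(v,w)$ be $v$-admissible. Then $2\pi c_1(X)$ contains a $(v,w)$-CSCK metric if and only if $A_X\geq S_g$ on $\cV$, with equality only at the valuations $\wt_\xi$.
If $g\geq0$, this is equivalent to the existence of a $(1,n+1-g)$-CSCK metric. If $g>0$, it is equivalent to the existence of a $g$-soliton.
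\end{corollary}

One would like to have no hypothesis on $g$ at all. This is impossible: Proposition \ref{prop:sharp} shows that without it Theorem \ref{thm:main} fails already on $\PP^1$, and that $g\geq0$ is the best lower bound that works for every $v$. For a fixed $v$, we do not claim that \eqref{eq:adm} is optimal.

The proof compares $M(\phi)$ with the average of $\beta$ over the Monge--Amp\`ere measure of $\phi$. It starts from the inequality $\phi\leq\phi_u+\phi(u)$, familiar from the valuative study of Ding stability \cite{BBJ21,BJ23}, which gives the comparison when $g\geq0$.
To absorb the negative part of $g$, we use the monotonicity of the energy restricted to the zero divisors of weight vectors.
Ekeland's variational principle then reduces the problem to valuations satisfying a strict minimality property. These are shown to be special by means of bounded complements and the finite generation theorem \cite{BLX22,LXZ22}, following the general strategy of \cite{LXZ22,BLXZ23}.

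\subsection{Application to CSCK metrics and extremal metrics}
Let $l_{\rm ext}$ be the extremal affine function of $(X,L)$, and let $\bar S=-nK_X\cdot L^{n-1}/L^n$. For a Fano manifold with $L=-K_X$, the Mabuchi constant is $M_X=\max_P(l_{\rm ext}-n)$.

\begin{corollary}\label{cor:ytd}
Let $(X,L)$ be any polarized manifold of dimension $n$.
\begin{enumerate}
\item[(a)] If $-K_X-\frac{\bar S}{n+1}L$ is big, then $2\pi c_1(L)$ contains a CSCK metric if and only if $(X,L)$ is K-polystable.
\item[(b)] Assume that $-K_X-\frac{\max_Pl_{\rm ext}}{n+1}L$ is big, or that $L=-K_X$ and $M_X\leq\frac{n+2}{n+1}$. Then $2\pi c_1(L)$ contains an extremal metric if and only if $(X,L)$ is relatively K-polystable.
\end{enumerate}
In each case the criteria {\rm(3)} and {\rm(4)} of Theorem \ref{thm:main} also apply, after rescaling $L$.
\end{corollary}

Theorem \ref{thm:known} covers the case $L=-K_X$, $M_X<1$.
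On a toric manifold all invariant valuations are of the form $\wt_\xi$, so every toric Fano manifold with $M_X\leq\frac{n+2}{n+1}$ has an extremal metric.
In the toric setting, sufficient conditions corresponding to $g\geq0$ go back to Zhou--Zhu \cite{ZZ08} and Delcroix--Jubert \cite{DJ23}.
The class in (a) appears, with a nefness assumption, in Dervan's alpha invariant criterion \cite{Der15}.
For surfaces, (a) overlaps with the recent differential-geometric work \cite{Surf26} on classes in the controlled cone.

\subsection{Application to a Fano threefold without Mabuchi solitons}
The threefolds in the Mori--Mukai family 2.28 have $M_X>2$. As noted in \cite{Nak26}, they carry no Mabuchi soliton, so Theorem \ref{thm:known} does not apply. They also lie outside the range of Corollary \ref{cor:ytd}. A sharper form of our argument, combined with a theorem of Wang \cite{Wan24}, gives the following.

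\begin{theorem}\label{thm:228}
The blow-up $X$ of $\PP^3$ along a smooth plane cubic admits an extremal metric in $2\pi c_1(X)$.
\end{theorem}

\begin{orga}
Section \ref{sec:prelim} recalls the non-Archimedean functionals and decomposes $M$. Section \ref{sec:comp} proves the comparison inequality for admissible weights, and Section \ref{sec:special} constructs special valuations. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}. Section \ref{sec:ex} contains the counterexamples and the proof of Theorem \ref{thm:228}.
\end{orga}

\section{Preliminaries on non-Archimedean functionals}\label{sec:prelim}

We refer to \cite{BHJ17,BJ22} for pluripotential theory on the Berkovich space $X^{\rm an}$ over the trivially valued field $\C$, and to \cite{BJ25} for its weighted version.
Write $R=\bigoplus_mR_m$ with $R_m=H^0(X,mL)$ and $m$ sufficiently divisible. Let $R_m=\bigoplus_\alpha R_{m,\alpha}$ be the weight decomposition. We put
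\[
A(u):=A_X(u)-u(\Theta).
\]

\subsection{Potentials and valuations}
Let $\cH$ be the set of functions
\begin{equation}\label{eq:FS}
\phi(u)=\frac1r\max_j\{\lambda_j-u(s_j)\}
\end{equation}
on $X^{\rm an}$, where $s_j\in R_r$ are weight vectors without common zeros and $\lambda_j\in\Q$. They correspond to equivariant ample test configurations, up to normalization and base change.
Let $\cC$ be the uniform closure of $\cH$, and let $\cE\supset\cC$ be its completion for the Darvas metric $d_1$.
A function $\phi\in\cC$ defines a norm on $R_m$, written additively:
\[
\chi_\phi(s)=\inf_u\{u(s)+m\phi(u)\}.
\]

For $u\in\cV$ put
\[
\phi_u(u'):=\sup_m\sup_{0\ne s\in R_m}\frac{u(s)-u'(s)}m\geq0 .
\]
Then $\phi_u\in\cC$, $\phi_u(u)=0$, $\chi_{\phi_u}=u$, and $\phi\leq\phi_u+\phi(u)$ for all $\phi\in\cC$. Moreover $\phi_u$ is, up to a constant, the only solution of $\MA(\phi)=\delta_u$ in $\cE$; see \cite[Section 12]{BJ22}.
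The \emph{real products} are the functions $\phi_{\wt_\xi}+c$ with $\xi\in\mathfrak t$ and $c\in\mathbb R$.
The formula
\[
d(u,u'):=\phi_u(u')+\phi_{u'}(u)
\]
defines a metric on the invariant valuations of linear growth, which include $\cV$. This metric is complete, since along a Cauchy sequence the numbers $u_j(s)/m$ converge uniformly in $m$ and $s$.

\subsection{Weighted energies}
Let $Z\subset X$ be an invariant subvariety. Denote by $w_{m,\alpha}(Z,\phi)$ the sum of the jumping numbers of the quotient norm induced by $\chi_\phi$ on the image of $R_{m,\alpha}$ in $H^0(Z,mL)$.
For $f\in C^0(P)$, $\phi\in\cC$ and an invariant prime divisor $Z$, set
\begin{align*}
E_f(\phi)&:=\lim_m\frac{n!}{m^{n+1}L^n}\sum_\alpha f(\alpha/m)\,w_{m,\alpha}(X,\phi),\\
G_{Z,f}(\phi)&:=\lim_m\frac{n!}{m^{n}L^n}\sum_\alpha f(\alpha/m)\,w_{m,\alpha}(Z,\phi).
\end{align*}
We extend $G_{Z,f}$ linearly to invariant $\Q$-divisors.
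The limits exist on $\cH$ by equivariant Riemann--Roch, and on $\cC$ by uniform approximation.
\emph{If $f\geq0$ and $D\geq0$, then $E_f$ and $G_{D,f}$ are nondecreasing in $\phi$.}
We write $S_f(u):=E_f(\phi_u)$ and $S:=S_1$.

Represent $\phi\in\cH$ by a smooth compactified equivariant test configuration $(\mathcal X,\mathcal L)$ with a morphism $p\colon\mathcal X\to X$ and central fibre $\sum b_iF_i$. Let $u_i\in\cV$ be the valuation of $F_i$. Then
\begin{equation}\label{eq:model}
\mathcal L=p^*L+\sum b_i\phi(u_i)F_i,\qquad p^*D=\overline D+\sum b_iu_i(D)F_i,
\end{equation}
where $\overline D$ is the closure of $D\times\C^*$.
Let $(\Omega,m_\Omega)$ be a fibrewise semipositive equivariant form in $c_1(\mathcal L)$. The measures $\nu_{u_i}:=\frac{b_i}{L^n}(m_\Omega)_*(\Omega^n|_{F_i})$ on $P$ are nonnegative and add up to $\DuH$. The weighted Monge--Amp\`ere measure is
\[
\MA_f(\phi)=\sum_i\Big(\int_Pf\,d\nu_{u_i}\Big)\delta_{u_i}.
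\]
Let $f$ be smooth. For a linearized $\Q$-line bundle $\mathcal B$ on $\mathcal X$ with equivariant curvature $(\theta,m_\theta)$, put
\[
(\mathcal B\cdot\mathcal L^n)_f:=\frac1{L^n}\int_{\mathcal X}\Big(f(m_\Omega)\,\theta\wedge\Omega^n+\frac{\langle f'(m_\Omega),m_\theta\rangle}{n+1}\,\Omega^{n+1}\Big).
\]
This depends only on the equivariant classes. The twisted energy of a linearized $\Q$-line bundle $B$ on $X$ is $E^B_f(\phi):=(p^*B\cdot\mathcal L^n)_f$.

By \cite{BJ25}, $E_f$, $E_f^B$ and $\MA_f$ extend continuously to $\cE$, the last one for the weak topology of measures. Since $|\MA_f|\leq\max|f|\cdot\MA$, we have $\MA_f(\phi_u)=(\int f)\delta_u$.

For rational $x_0\in\mathfrak t^*$, let $L-x_0$ denote $L$ with its weights shifted by $-x_0$. Invariant divisors are linearized so that their canonical sections are invariant.

\begin{lemma}\label{lem:twist}
Let $\phi\in\cC$, $f\in C^\infty(P)$, and let $D$ be an effective invariant $\Q$-divisor. Then
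\[
E_f^{D}(\phi)=G_{D,f}(\phi)+\int u(D)\,\MA_f(\phi),\qquad
E_f^{L-x_0}(\phi)=E_{\cT_{x_0}f}(\phi)-\int\phi\,\MA_f(\phi).
\]
In particular, if $0\neq s\in R_{k,kx_0}$ and $D=\frac1k\operatorname{div}(s)$, then
\begin{equation}\label{eq:section}
G_{D,f}(\phi)=E_{\cT_{x_0}f}(\phi)-\int\Big(\phi(u)+\frac{u(s)}k\Big)\MA_f(\phi).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\phi\in\cH$. For an invariant divisor $\mathcal D$ on $\mathcal X$, the equivariant Poincar\'e--Lelong formula gives $(\mathcal D\cdot\mathcal L^n)_f=\frac1{L^n}\int_{\mathcal D}f(m_\Omega)\Omega^n$. Equivariant Riemann--Roch gives
\[
E_f(\phi)=\frac1{(n+1)L^n}\int_{\mathcal X}f(m_\Omega)\Omega^{n+1},\qquad G_{D,f}(\phi)=(\overline D\cdot\mathcal L^n)_f .
\]
Taking $(\theta,m_\theta)=(\Omega,m_\Omega-x_0)$, we get $((\mathcal L-x_0)\cdot\mathcal L^n)_f=E_{\cT_{x_0}f}(\phi)$. Both identities now follow from \eqref{eq:model}.

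In general, let $\phi_j\in\cH$ tend uniformly to $\phi$. Only the term $\int u(D)\MA_f(\phi_j)$ needs care.
Choose $s\in R_k$ with $\operatorname{div}(s)\geq D$. The functions $h_C(u)=-\frac1k\min\{u(s),C\}$ are psh, so integration by parts gives
\[
\Big|\int h_C\,(\MA(\phi_j)-\MA(\phi))\Big|\leq2n\sup|\phi_j-\phi|
\]
for all $C$. Hence $u(s)$ is $\MA(\phi)$-integrable, and
\[
\int(u(s)-C)_+\MA(\phi_j)\leq\int(u(s)-C)_+\MA(\phi)+4nk\sup|\phi_j-\phi| .
\]
Thus $u(D)$ is uniformly integrable for the measures $|\MA_f(\phi_j)|$. As $\min\{u(D),C\}$ is continuous, the term converges.
\end{proof}

\subsection{The Mabuchi functional}
The functional $M\colon\cE\to\mathbb R\cup\{+\infty\}$ is
\[
M(\phi)=\int A_X\,\MA_v(\phi)+E_v^{K_X}(\phi)+E_{vw}(\phi).
\]
It is translation invariant by the normalization of $w$. Put $G:=G_{\Theta,v}$. Since $K_X=-L-\Theta$ and $g=\cT_0v-vw$, Lemma \ref{lem:twist} yields, for $\phi\in\cC$ and $u\in\cV$,
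\begin{equation}\label{eq:M}
M(\phi)=\int(A+\phi)\,\MA_v(\phi)-E_g(\phi)-G(\phi),\qquad
\beta(u)=A(u)-S_g(u)-G(\phi_u).
\end{equation}

We use the following two results.

\begin{theorem}\label{thm:input}
\begin{enumerate}
\item[(i)] {\rm(\cite[Theorem B]{BJ25}, \cite{JP26})} A $T$-invariant $(v,w)$-CSCK metric exists in $2\pi c_1(L)$ if and only if $M\geq0$ on $\cE$, with equality only for real products.
\item[(ii)] {\rm(\cite[Corollary A]{Tru26})} Every $\phi\in\cE$ is a $d_1$-limit of functions $\phi_j\in\cH$ with $\int A_X\MA(\phi_j)\to\int A_X\MA(\phi)$. For such a sequence, $M(\phi_j)\to M(\phi)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) is worded in \cite{BJ25} for log-concave $v$, and for $w$ a positive function times the associated extremal affine function. Neither restriction is needed.
Existence is equivalent to $T_\C$-coercivity of the Mabuchi energy for all $v>0$ and $w$, by \cite{AJL23,DJL,HanLiu,JP26}; see \cite[Theorem 4.1]{Nak26}.
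The passage from coercivity to slopes along geodesic rays \cite[Section 2]{BJ25} uses the convexity and strong lower semicontinuity of the energy, which hold for all weights \cite{AJL23}.
In the slope formula of \cite{BJ25}, $w$ enters only through the term $E_{vw}$, which is linear in $w$.

For the last assertion of (ii), take $C>\max v$. The entropies with weights $v$ and $C-v$ are lower semicontinuous and their sum converges, so each of them converges.
\end{remark}

\section{Admissible weights and the comparison inequality}\label{sec:comp}

\subsection{Two classes of admissible weights}

\begin{lemma}\label{lem:adm}
\begin{enumerate}
\item[(a)] If $g\geq0$ and $g\not\equiv0$, then $g$ is $v$-admissible for every $v$.
\item[(b)] If $g$ is affine, $\int g=1$ and $g\geq-\frac1{n+1}$, then $g$ is $1$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $\dim P>0$. Choose an open ball $B\subset P$ with $\inf_Bg>0$, and take $\kappa$ supported in $B$, so that $b\in B$.
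For $\rho=(r^2+|x-b|^2)^{-(n+2)/2}$ we have
\[
\cT_b\rho=\rho\cdot\frac{(n+1)r^2-|x-b|^2}{r^2+|x-b|^2}.
\]
If $r$ is small, $\cT_b\rho+\tau\kappa$ is therefore negative on $P\setminus B$. A small positive multiple of $\rho$ then satisfies \eqref{eq:adm}.

(b) Put $z=g-1$, so that $\int z=0$ and $z\geq-\frac{n+2}{n+1}$. We may assume $z\not\equiv0$.
For small $\eta>0$, choose a smooth function $\vartheta$ on $\mathbb R$ with $0\leq\vartheta'\leq1$, equal to the identity on $(-\infty,0]$ and constant on $[\eta,\infty)$. Take
\[
\rho=\frac1{n+1}+\frac{\vartheta(z)}{n+2}\geq0,\qquad\kappa=\frac{(z-\eta)_+}{\int(z-\eta)_+}.
\]
Then $z(b)=\int z\kappa>0$, and
\[
(n+2)(g-\cT_b\rho)=(n+1)(z-\vartheta(z))+z(1-\vartheta'(z))+z(b)\vartheta'(z).
\]
The three terms are nonnegative and do not vanish simultaneously. This proves \eqref{eq:adm} on $\{z\leq\eta\}$, where $\kappa=0$.
On $\{z\geq\eta\}$ we have $g-\cT_b\rho=z-\frac{n+1}{n+2}\vartheta(z)>z-\eta$.
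Finally, $\min\{z,0\}\leq\vartheta(z)\leq\eta$ gives $\tau\leq(\eta+\int z_+)/(n+2)$. For small $\eta$ this is at most $\int(z-\eta)_+$, so $\tau\kappa\leq(z-\eta)_+$.
\end{proof}

\subsection{Comparison with valuations}
For $u\in\cV$ and $\phi\in\cC$ put
\[
J_f(u,\phi):=E_f(\phi_u+\phi(u))-E_f(\phi),\qquad J:=J_1.
\]
This is linear and continuous in $f\in C^0(P)$, and nonnegative when $f\geq0$. Also $J(u,\phi)=d_1(\phi_u+\phi(u),\phi)$.
The next lemma is the source of the extra positivity.

\begin{lemma}\label{lem:key}
Let $\phi\in\cC$ be such that $\MA(\phi)$ is supported on a finite subset of $\cV$. Let $\rho,\kappa,b$ be as in Definition \ref{def:adm}. Then for all $u\in\cV$,
\begin{equation}\label{eq:key}
J_{\cT_b\rho}(u,\phi)\geq\Big(\int\rho\Big)J_\kappa(u,\phi)-\int J_\kappa(u',\phi)\,\MA_\rho(\phi)(du').
\end{equation}
Moreover, for all $u,u'\in\cV$,
\begin{equation}\label{eq:Jd}
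(n+1)J(u',\phi_u)\geq d(u,u').
\end{equation}
\end{lemma}

\begin{proof}
For $0\ne s\in R_k$ and $u\in\cV$ write $\gamma_u(s):=\phi(u)+(u(s)-\chi_\phi(s))/k\geq0$.
Let $s$ have weight $kx_0$, and put $D=\frac1k\operatorname{div}(s)$. Since $\rho\geq0$, we have $G_{D,\rho}(\phi_u+\phi(u))\geq G_{D,\rho}(\phi)$. By \eqref{eq:section}, and since $\MA_\rho(\phi)$ has mass $\int\rho$, this reads
\begin{equation}\label{eq:onesection}
J_{\cT_{x_0}\rho}(u,\phi)\geq\Big(\int\rho\Big)\gamma_u(s)-\int\gamma_{u'}(s)\,\MA_\rho(\phi)(du').
\end{equation}

Choose a basis $s_1,\dots,s_{N_k}$ of $R_k$ made of vectors of weights $kx_i$, which diagonalizes both $u$ and $\chi_\phi$. Then
\[
\lim_k\frac1{N_k}\sum_i\kappa(x_i)\gamma_u(s_i)=J_\kappa(u,\phi).
\]
For any $u'\in\cV$, the sum of the values of $u'$ on a basis of a weight space is at most the sum of its jumping numbers. Hence
\[
\limsup_k\frac1{N_k}\sum_i\kappa(x_i)\gamma_{u'}(s_i)\leq J_\kappa(u',\phi).
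\]
Since $\cT_{x_0}\rho$ is affine in $x_0$, the functions $N_k^{-1}\sum_i\kappa(x_i)\cT_{x_i}\rho$ converge uniformly to $\cT_b\rho$. Summing \eqref{eq:onesection} over the basis with coefficients $\kappa(x_i)/N_k$, we obtain \eqref{eq:key}.

Now take $\phi=\phi_u$ and $\rho=1$. Then $\gamma_u=0$, and \eqref{eq:onesection} for the valuation $u'$ gives
\[
(n+1)J(u',\phi_u)\geq\phi_u(u')+\frac{u'(s)-u(s)}k
\]
for every weight vector $s$. As $u$ and $u'$ are invariant, the supremum of the right-hand side is $d(u,u')$.
\end{proof}

\begin{proposition}\label{prop:comp}
If $g$ is $v$-admissible, there is $\e_0>0$ such that, for all $\phi\in\cH$ and $u,u'\in\cV$,
\begin{gather}
M(\phi)\geq\int\big(\beta+\e_0J(\,\cdot\,,\phi)\big)\,\MA_v(\phi),\label{eq:comp}\\
A(u')+\phi_u(u')-A(u)\geq\beta(u')-\beta(u)+\e_0J(u',\phi_u).\label{eq:pair}
\end{gather}
\end{proposition}

\begin{proof}
Choose $\e_0>0$ with $g\geq\cT_b\rho+\tau\kappa+\e_0$.
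Let $\phi\in\cC$, $u'\in\cV$ and $\psi=\phi_{u'}+\phi(u')\geq\phi$.
By translation invariance and \eqref{eq:M}, we have $\beta(u')=M(\psi)=A(u')+\phi(u')-E_g(\psi)-G(\psi)$. Since $G(\psi)\geq G(\phi)$, it follows that
\begin{equation}\label{eq:pointwise}
A(u')+\phi(u')-E_g(\phi)-G(\phi)\geq\beta(u')+J_{\cT_b\rho+\tau\kappa}(u',\phi)+\e_0J(u',\phi).
\end{equation}

For $\phi\in\cH$, integrate \eqref{eq:pointwise} against the probability measure $\MA_v(\phi)$. The left-hand side becomes $M(\phi)$.
By \eqref{eq:key} and the inequality $\MA_\rho\leq\max(\rho/v)\,\MA_v$,
\[
\int J_{\cT_b\rho}(\,\cdot\,,\phi)\,\MA_v(\phi)\geq-\tau\int J_\kappa(\,\cdot\,,\phi)\,\MA_v(\phi).
\]
This proves \eqref{eq:comp}.

For $\phi=\phi_u$, the measure $\MA_\rho(\phi)$ is carried by $u$, and $J_\kappa(u,\phi_u)=0$. So \eqref{eq:key} gives $J_{\cT_b\rho}(u',\phi_u)\geq0$, and $J_{\tau\kappa}\geq0$ as well. Since $E_g(\phi_u)+G(\phi_u)=A(u)-\beta(u)$, inequality \eqref{eq:pointwise} gives \eqref{eq:pair}.
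\end{proof}

\section{Special valuations}\label{sec:special}

In this section $(X,\Theta)$ is klt, hence log Fano. Its alpha invariant is positive, so there is $\alpha_0>0$ with
\begin{equation}\label{eq:alpha}
A(u)\geq\alpha_0\,u(s)/k\qquad\text{for all valuations $u$ and all }0\neq s\in R_k .
\end{equation}

A \emph{complement} of a log Fano pair $(X,\Delta)$ is an effective $\Q$-divisor $\Gamma\sim_\Q-(K_X+\Delta)$ with $(X,\Delta+\Gamma)$ lc. It is an \emph{$N$-complement} if $N(K_X+\Delta+\Gamma)\sim0$.
It is \emph{special} for a log smooth model $(Y,F)$ if its strict transform dominates an effective ample $\Q$-divisor whose support contains no stratum of $(Y,F)$.
We write $\QM(Y,F)$ for the cone complex of monomial valuations. We need the following results.

\begin{enumerate}
\item[(C1)] (\cite[Theorem 3.5]{BLX22}) For a log Fano pair there is an integer $N$ such that every divisorial lc place of a complement is an lc place of an $N$-complement.
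\item[(C2)] (\cite[Theorem 4.2]{LXZ22}) If $u\in\QM(Y,F)$ is an lc place of a special complement, then $\operatorname{gr}_uR$ is finitely generated and the induced degeneration of the pair is klt. For divisorial $u$, this degeneration is a special test configuration.
\item[(C3)] (\cite[Lemma 2.10]{LXZ22}, following the proof in \cite{LX18}) Let $u\in\QM(Y,F)$, and suppose that the initial forms of $s_1,\dots,s_l$ generate $\operatorname{gr}_uR$. Let $\Sigma$ be the smallest rational linear subspace containing $u$. For $u'\in\Sigma$ near $u$, there is an isomorphism $\operatorname{gr}_uR\cong\operatorname{gr}_{u'}R$ matching the initial forms of the $s_j$.
\end{enumerate}

We call a nontrivial $u\in\cV$ \emph{special} if it satisfies the hypothesis of (C2) for $(X,\Theta)$ on some equivariant model $(Y,F)$.

\begin{proposition}\label{prop:special}
Let $u\in\cV$ be nontrivial. Suppose that, for some $c>0$,
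\begin{equation}\label{eq:strict}
A(u')+\phi_u(u')-A(u)\geq c\,d(u,u')\qquad\text{for all }u'\in\cV .
\end{equation}
Then $u$ is special.
\end{proposition}

\begin{proof}
Fix a rational number $0<\e<\min\{c/2,\alpha_0,1\}$.

\emph{Step 1. For every nonzero invariant subspace $V\subset R_k$ and very general $D\in\frac1k|V|$, the valuation $u$ is an lc place of a complement $\Gamma\geq\e D$ of $(X,\Theta)$.}

Write $u'(V)=\min_{s\in V}u'(s)$ and $A'(u')=A(u')-\e u'(V)/k$. By \eqref{eq:alpha}, $A'\geq(1-\e/\alpha_0)A$.
Since $(u'(V)-u(V))/k+\phi_u(u')\leq d(u,u')$, the hypothesis gives
\begin{equation}\label{eq:strict2}
A'(u')+(1-\e)\phi_u(u')-A'(u)\geq\e\,d(u,u')\qquad(u'\in\cV).
\end{equation}

Let $\phi_m\in\cH$ converge uniformly to $\phi_u$. Write $\phi_m$ as in \eqref{eq:FS}, and take an equivariant log resolution of $\Theta$, the base ideal of $V$ and the divisors of the $s_j$.
The function $A'+(1-\e)\phi_m$ does not increase under retraction to the cone complex of this resolution. On the complex it is rational piecewise affine and tends to $+\infty$ at infinity.
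Its minimum over all valuations is therefore attained at a rational point $u_m\in\cV$. Write the minimum as $(1-\e)\ell$, with $\ell\in\Q$.
Comparing the values at $u_m$ and $u$ and using \eqref{eq:strict2}, we get $\e\,d(u,u_m)\leq2\sup|\phi_m-\phi_u|$, and then
\begin{equation}\label{eq:conv}
d(u,u_m)\to0,\qquad A'(u_m)\to A'(u).
\end{equation}
In particular $u_m$ is nontrivial for large $m$.

Consider the rational polytope
\[
\Pi=\Big\{t_j\geq0:\ \sum t_j=1,\ \sum t_j\lambda_j\geq r\ell\Big\}.
\]
It is nonempty, as one sees by evaluating $A'+(1-\e)\phi_m$ at the trivial valuation. For divisible $q$, let $V'\subset R_{qr}$ be spanned by the monomials $\prod s_j^{qt_j}$ with $t$ a vertex of $\Pi$.
For any valuation $u'$, linear programming duality gives
\[
\frac{u'(V')}{qr}=\min_{t\in\Pi}\sum_j\frac{t_ju'(s_j)}r=\sup_{y>0}\,y\big(\ell-\phi_m(u'/y)\big)\leq\frac{A'(u')}{1-\e}.
\]
Equality holds for $u'=u_m$, by taking $y=1$.
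By Bertini's theorem, for general $D\in\frac1k|V|$ and $D'\in\frac1{qr}|V'|$, the pair $(X,\Delta)$ with $\Delta=\Theta+\e D$ is log Fano, and $(1-\e)D'$ is a complement of it with lc place $u_m$.
A very general $D$ works for all $m$ and satisfies $A_{X,\Delta}=A'$ at $u$ and at every $u_m$.

By (C1), $u_m$ is an lc place of an $N$-complement $\Gamma_m$ of $(X,\Delta)$, with $N$ independent of $m$. After replacing $N$ by a multiple, all the $N\Gamma_m$ lie in $|N(1-\e)L|$.
We have $u_m(\Gamma_m)=A'(u_m)$ and $|u(\Gamma_m)-u_m(\Gamma_m)|\leq d(u,u_m)$. So $u(\Gamma_m)\to A_{X,\Delta}(u)$ by \eqref{eq:conv}.
A valuation takes only finitely many values on a linear system. Hence $u(\Gamma_m)=A_{X,\Delta}(u)$ for large $m$, and we take $\Gamma=\e D+\Gamma_m$.

\emph{Step 2.}
By Step 1 with $V=R_k$, $u$ is an lc place of some complement $\frac1{k'}\operatorname{div}(s)$. Let $\mathfrak c$ be the invariant ideal generated by the weight components of $s$.
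Then $\mathfrak c$ contains the ideal of $s$, and $u(\mathfrak c)=u(s)$. So $(X,\Theta+\mathfrak c^{1/k'})$ is lc and has $u$ as an lc place. It follows that $u\in\QM(Y,F)$ for an equivariant log resolution $\pi\colon(Y,F)\to X$ of $\Theta$ and $\mathfrak c$.

Let $H$ be very ample on $Y$. Choose $k$ and an invariant effective divisor $H_0\sim k\pi^*L-H$, and apply Step 1 to the invariant linear system $H_0+|H|\subset|k\pi^*L|$.
The strict transform of the resulting complement dominates $\frac\e kH'$ for a general $H'\in|H|$. This complement is thus special for $(Y,F)$.
\end{proof}

\begin{lemma}\label{lem:concave}
Let $u$ be special, and let $\Sigma$ be as in {\rm(C3)}. Then $u$ has a convex neighbourhood $U$ in $\Sigma$ which consists of special valuations and on which $\beta$ is concave.
\end{lemma}

\begin{proof}
For a fixed section $s$, the function $u'\mapsto u'(s)$ is rational piecewise linear, hence linear near $u$ in $\Sigma$. The function $A$ is linear there too.
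If $\Gamma$ is the special complement, then $A(u')-u'(\Gamma)$ is linear and nonnegative near $u$, and vanishes at $u$. It therefore vanishes identically, which proves the first assertion.

Take weight vectors $s_1,\dots,s_l$ as in (C3). Each $R_{m,\alpha}$ has a basis of monomials in the $s_j$ which diagonalizes all $u'\in U$ at once, and the value of $u'$ on each monomial is linear in $u'$.
Hence $S_g$ is linear on $U$.
For an invariant prime divisor $Z$, the number $w_{m,\alpha}(Z,\phi_{u'})$ is the maximum of the sums of these values, over the subsets of the basis that restrict to a basis on $Z$. It is thus convex in $u'$, and so is $G(\phi_{u'})$. The claim follows from \eqref{eq:M}.
\end{proof}

\begin{proposition}\label{prop:ekeland}
Assume that $g$ is $v$-admissible. For every $u_0\in\cV$ there is $u\in\cV$, trivial or special, such that either $u=u_0$ or $\beta(u)<\beta(u_0)$.
\end{proposition}

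\begin{proof}
Fix $0<\e<\min\{\e_0,\alpha_0,1\}$. On the complete metric space of invariant valuations of linear growth, consider
\[
\Phi(u):=A(u)+(1-\e)\phi_{u_0}(u)-\e S(u)\in\mathbb R\cup\{+\infty\}.
\]
It is nonnegative by \eqref{eq:alpha}. It is lower semicontinuous, because $A_X$ is, while $u(\Theta)$, $\phi_{u_0}(u)$ and $S(u)$ are Lipschitz for $d$.
Put $c=\frac\e{2(n+1)}$. Ekeland's principle \cite{Eke74} gives $u\in\cV$ such that
\[
\Phi(u)\leq\Phi(u_0)\qquad\text{and}\qquad\Phi(u')\geq\Phi(u)-c\,d(u,u')\ \text{ for all }u'.
\]

Recall that $J(u',\phi_u)=S(u')+\phi_u(u')-S(u)$, and note that $\phi_{u_0}(u')\leq\phi_{u_0}(u)+\phi_u(u')$. The second property and \eqref{eq:Jd} give
\[
A(u')+\phi_u(u')-A(u)\geq\e J(u',\phi_u)-c\,d(u,u')\geq c\,d(u,u').
\]
By Proposition \ref{prop:special}, $u$ is trivial or special.

The first property reads $A(u)+\phi_{u_0}(u)-A(u_0)\leq\e J(u,\phi_{u_0})$. Combining it with \eqref{eq:pair} and \eqref{eq:Jd}, we get
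\[
\beta(u)\leq\beta(u_0)-(\e_0-\e)J(u,\phi_{u_0})\leq\beta(u_0)-\frac{\e_0-\e}{n+1}\,d(u,u_0).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The implication (1)$\Rightarrow$(2) is contained in Theorem \ref{thm:input}(i).

\smallskip
(2)$\Rightarrow$(3). We only have to show that $(X,\Theta)$ is klt. By Theorem \ref{thm:input}(ii), $M\geq0$ on $\cE$, so $\beta\geq0$ on $\cV$.
Apply \eqref{eq:pair} with $u$ trivial. It gives $A(u')\geq\e_0S(u')>0$ for every nontrivial $u'\in\cV$. In particular this holds for the divisors on an equivariant log resolution of $(X,\Theta)$, so the pair is klt.

\smallskip
(3)$\Rightarrow$(4). Let $u$ be special, and take $U$ as in Lemma \ref{lem:concave}.
By (C2), the rational points of $U$ define equivariant special test configurations, up to scaling. So $\beta\geq0$ at these points, and hence on $U$ by continuity.
If $\beta(u)=0$, then concavity forces $\beta=0$ on $U$. All rational points of $U$ are then of the form $\wt_\xi$, and so is their limit $u$.

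Thus (4) holds for special valuations, and it clearly holds for the trivial one. By Proposition \ref{prop:ekeland}, every other $u_0\in\cV$ satisfies $\beta(u_0)>0$.

\smallskip
(4)$\Rightarrow$(1). By \eqref{eq:comp}, $M\geq0$ on $\cH$, and therefore on $\cE$ by Theorem \ref{thm:input}(ii).
Suppose that $\phi\in\cE$ has $M(\phi)=0$. Choose $\phi_j\in\cH$ with $\phi_j\to\phi$ and $M(\phi_j)\to0$.
By \eqref{eq:comp} there is $u_j$ in the support of $\MA_v(\phi_j)$ with
\[
\e_0\,d_1\big(\phi_{u_j}+\phi_j(u_j),\phi_j\big)=\e_0J(u_j,\phi_j)\leq M(\phi_j)\to0 .
\]
Hence $\phi_{u_j}+\phi_j(u_j)\to\phi$ in $\cE$, and $\delta_{u_j}\to\MA(\phi)$ weakly.
A weak limit of Dirac masses on a compact Hausdorff space is a Dirac mass. So $\MA(\phi)=\delta_u$ for an invariant point $u\in X^{\rm an}$, and $u\in\cV$ because $M(\phi)$ is finite.
Then $\phi-\phi_u$ is constant, and $\beta(u)=0$. By (4), $\phi$ is a real product. Theorem \ref{thm:input}(i) now gives the metric. \qed

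\begin{proof}[Proof of Corollary \ref{cor:fano}]
Take $\Theta=0$. Then $G=0$ and $\beta=A_X-S_g$. Translation invariance in \eqref{eq:M} gives $\int g=1$.
The pairs $(1,n+1-g)$ and, when $g>0$, $(g,n+\langle(\log g)',x\rangle)$ both have associated weight $g$. The weighted CSCK metrics for the second pair are exactly the $g$-solitons \cite{AJL23}. It remains to apply Theorem \ref{thm:main} and Lemma \ref{lem:adm}(a) to these pairs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ytd}]
Let $l=\bar S$ in case (a) and $l=l_{\rm ext}$ in case (b). Put $\sigma=\max_Pl\geq\bar S$, and suppose that $-K_X-\frac\sigma{n+1}L$ is big.
Intersecting with $L^{n-1}$ gives $\bar S/n>\sigma/(n+1)\geq\bar S/(n+1)$, so $\sigma>0$.
Choose a rational $c>\frac\sigma{n+1}$ with $-K_X-cL$ still big, and an invariant effective divisor $\Theta\sim_\Q-K_X-cL$.
For the polarization $cL$ the weights are $v=1$ and $w=l/c$, so $g=n+1-l/c>0$ and Theorem \ref{thm:main} applies.
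For (a), note that K-polystability implies its equivariant version, and that it follows from the existence of a CSCK metric \cite{BDL20}.

If $L=-K_X$ and $M_X\leq\frac{n+2}{n+1}$, then $g=n+1-l_{\rm ext}\geq-\frac1{n+1}$. This weight is $1$-admissible by Lemma \ref{lem:adm}(b).
\end{proof}

\section{Examples with sign-changing weights}\label{sec:ex}

\subsection{Necessity of a hypothesis on the weight}
The first example below is modelled on the irrational double root phenomenon of \cite{ACGT08}.

\begin{proposition}\label{prop:sharp}
Let $X=\PP^1$ and $\Theta=0$.
\begin{enumerate}
\item[(a)] There is $w$ such that, for $v=1$, conditions {\rm(2)--(4)} of Theorem \ref{thm:main} hold but {\rm(1)} fails.
\item[(b)] For every $\e>0$ there are pairs $(v_1,w_1)$ and $(v_2,w_2)$ with the same weight $g>-\e$, both satisfying {\rm(3)} and {\rm(4)}, such that {\rm(1)} holds for the first while {\rm(1)} and {\rm(2)} fail for the second.
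\end{enumerate}
\end{proposition}

\begin{proof}
Here $P=[-1,1]$ and $\DuH=dx/2$. All invariant valuations are of the form $\wt_\xi$, so (3) and (4) hold whenever $g$ is even.
Equivariant test configurations correspond to rational piecewise affine convex functions $f$. For even $g$, formula \eqref{eq:M} becomes
\[
M(f)=\frac12\int_{-1}^1\big((xf'-f)v+fg\big)dx=\frac12\int_{-1}^1Q\,df',
\]
where
\[
Q(a)=-a\int_{-1}^av\,dx+\int_{-1}^a(a-x)g\,dx .
\]
We have $Q''=-vw$, $Q(\pm1)=0$ and $Q'(\pm1)=\mp v(\pm1)$. These are the equations satisfied by $v$ times the momentum profile of a $(v,w)$-CSCK metric. So a solution exists if and only if $Q>0$ on $(-1,1)$.

(a) Take $v=1$, $Q=2(1-x^2)(x^2-\frac12)^2$ and $w=-Q''$. Then $Q\geq0$, and its interior zeros are irrational. So (2) holds and (1) fails.

(b) Take $g=1+t(1-3x^2)$ with $\frac12<t<2$. Its minimum is $g(\pm1)=1-2t$, which is negative and as close to $0$ as we wish.
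For $v_1=1$ we get $Q=\frac12(1-x^2)-\frac t4(1-x^2)^2>0$ on $(-1,1)$.
Fix a rational $a\in(-1,0)$ with $g<0$ on $[-1,a]$. If $v_2$ is small enough on $[-1,a]$, then $Q(a)<0$. In both cases $w_i$ is defined by \eqref{eq:g}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:228}}
Let $X$ be the blow-up of $\PP^3$ along the smooth curve $\{y_3=q(y_0,y_1,y_2)=0\}$, where $\deg q=3$, and let $L=-K_X$. The maximal torus has rank one and scales $y_3$. For $0\leq j\leq4m$,
\begin{equation}\label{eq:weights}
R_{m,j-3m}=y_3^{4m-j}\,q^{(j-3m)_+}\,\C[y_0,y_1,y_2]_{j-3(j-3m)_+}.
\end{equation}
Thus $P=[-3,1]$ and $\DuH=W\,dx$, where $W=\frac3{40}(3+x)^2$ for $x\leq0$ and $W=\frac3{40}(3-2x)^2$ for $x\geq0$.
Call a weight $f$ \emph{balanced} if $\int f=1$ and $\int xf=0$.
Since $\int x=-\frac{63}{160}$ and $\int x^2=\frac{267}{400}$, the balanced affine function is
\[
g=4-l_{\rm ext}=\frac{5696+3360x}{4373}.
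\]
In particular $M_X=1-g(-3)=8757/4373$.
For balanced $f$, let $M_f$ be the functional \eqref{eq:M} with $v=1$ and associated weight $f$.

Wang \cite{Wan24} proved that $X$ admits an $f$-soliton for every smooth positive balanced $f$. By Corollary \ref{cor:fano}, $A_X\geq S_f$ on $\cV$ for all such $f$.

Put $s_0=y_3^4\in R_{1,-3}$. By \eqref{eq:weights}, we have $S_f(u)=\int_PS^x(u)fW\,dx$ for $u\in\cV$, where
\[
S^x(u)=\begin{cases}u(s_0)+(3+x)\sigma(u)&(x\leq0),\\ u(s_0)+x\,u(q/y_3^3)+(3-2x)\sigma(u)&(x\geq0).\end{cases}
\]
Here $\sigma(u)$ is the limit as $j\to\infty$ of the mean of $u(F/y_3^j)/j$ over a basis of forms $F\in\C[y_0,y_1,y_2]_j$ diagonalizing $u$.
Since $S^x(u)$ is continuous in $x$, approximation gives
\begin{equation}\label{eq:wang}
A_X(u)\geq\int_PS^x(u)\,d\lambda(x)\quad\text{for every probability measure $\lambda$ with barycentre }0 .
\end{equation}

Fix $\phi\in\cH$, and write $E_f(\phi)=\int_PefW\,dx$ with $e$ bounded. For each $u\in\cV$ we have $e\leq\ell_u$, where $\ell_u(x):=S^x(u)+\phi(u)$.
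Over $[-3,0]$, the Okounkov body for the monomial order is the cone over a triangle, with apex at $x=-3$. The function $e(x)$ is the mean of the concave transform \cite{BC11} of $\chi_\phi$ over the slice at $x$. The slices are homothetic, so $e$ is concave on $(-3,0)$.

\begin{lemma}\label{lem:cone}
For $-3<a<0$, with the measures $\nu_u$ of Section \ref{sec:prelim},
\[
\sum_u\big(A_X(u)+\phi(u)\big)\,\nu_u([-3,a])\geq\int_{-3}^a(e-xe')W\,dx .
\]
\end{lemma}

\begin{proof}
The sections that do not vanish identically on a component of $\operatorname{div}(s_0)$ have weights in $[0,m]$, by \eqref{eq:weights}. So $G_{\operatorname{div}(s_0),f}=0$ for smooth $f$ compactly supported in $(-3,0)$. For such $f$, formula \eqref{eq:section} and an integration by parts give
\begin{equation}\label{eq:euler}
\sum_u\ell_u(-3)\int_P f\,d\nu_u=\int_P\big(4f+(x+3)f'\big)eW\,dx=\int_P f\,\big(e-(x+3)e'\big)W\,dx .
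\end{equation}
The function $\ell_u$ is affine on $[-3,0]$. By \eqref{eq:wang} with $\lambda=\delta_0$, for $-3<x<0$ we get
\[
A_X(u)+\phi(u)\geq\ell_u(0)\geq\frac3{x+3}\,e(x)+\frac x{x+3}\,\ell_u(-3).
\]
Let $\rho\geq0$ be smooth and compactly supported in $(-3,0)$. Integrate the last inequality against $\rho\,d\nu_u$, sum over $u$, and use \eqref{eq:euler} with $f=\rho x/(x+3)$. The right-hand side becomes $\int_P\rho(e-xe')W\,dx$.
Finally let $\rho$ tend to the indicator function of $(-3,a)$. This is allowed because $\nu_u\leq W\,dx$ and $|e'|\leq C/(x+3)$ away from $0$.
\end{proof}

\begin{lemma}\label{lem:semi}
If $f$ is balanced and uniformly close enough to $g$, then $M_f\geq0$ on $\cH$.
\end{lemma}

\begin{proof}
Take $a=-\frac53$. Then $f>0$ on $[a,1]$, and $-1.01\leq f<1$ on $[-3,a]$.
For $f=g$ one computes
\[
\int_{-3}^a(1-g)W\,dx=0.0731\ldots,\qquad\int_{-3}^axgW\,dx=0.0307\ldots .
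\]
Let $\lambda_0$ be the uniform measure on an interval $[-b',0]$ that has mass $\int_{-3}^a(1-f)W\,dx$ and first moment $-\int_{-3}^axfW\,dx$.
For $f$ near $g$ we have $0<b'<0.85$, and the density of $\lambda_0$ is less than $0.09$, whereas $fW>0.15$ on $[-1,0]$.
Hence $\lambda_1:=1_{[a,1]}fW\,dx-\lambda_0$ is a nonnegative measure. It has barycentre $0$ and mass $\int_a^1W\,dx=\sum_u\nu_u([a,1])$.
By \eqref{eq:wang} and $\ell_u\geq e$,
\[
\sum_u\big(A_X(u)+\phi(u)\big)\nu_u([a,1])\geq\int_P e\,d\lambda_1 .
\]
Together with \eqref{eq:M} and Lemma \ref{lem:cone}, this gives
\[
M_f(\phi)\geq\int_{-3}^a\big((1-f)e-xe'\big)W\,dx-\int_P e\,d\lambda_0 .
\]

By the choice of $\lambda_0$, the right-hand side vanishes when $e$ is affine. Subtracting a supporting line at $a$, we may assume that $e\leq0=e(a)$ on $(-3,0)$. Then $-\int_P e\,d\lambda_0\geq0$.
On $(-3,a)$, concavity gives $e'\geq0$ and $e\geq-(a-x)e'$. Therefore
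\[
(1-f)e-xe'\geq\big(-a+(a-x)f\big)e'\geq\Big(\frac53-\frac43\cdot1.01\Big)e'\geq0.\qedhere
\]
\end{proof}

To finish the proof of Theorem \ref{thm:228}, fix a smooth positive balanced weight $g_0$. For small $\eta>0$ write $g=\eta g_0+(1-\eta)f$, with $f$ as in Lemma \ref{lem:semi}. Then
\[
M_g=\eta M_{g_0}+(1-\eta)M_f\geq\eta M_{g_0}
\]
on $\cH$, and hence on $\cE$ by Theorem \ref{thm:input}(ii).
A $g_0$-soliton exists, so a $(1,4-g_0)$-CSCK metric exists by Corollary \ref{cor:fano}. By Theorem \ref{thm:input}(i), $M_{g_0}$ is nonnegative on $\cE$ and vanishes only on real products.
The same is then true of $M_g$, and Theorem \ref{thm:input}(i) provides a $(1,l_{\rm ext})$-CSCK metric, that is, an extremal metric. \qed

\begin{thebibliography}{99}

\bibitem{ACGT08} V.~Apostolov, D.~Calderbank, P.~Gauduchon and C.~T{\o}nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry III}, Invent. Math. 173 (2008).

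\bibitem{AJL23} V.~Apostolov, S.~Jubert and A.~Lahdili, \emph{Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki metrics}, Geom. Topol. 27 (2023).

\bibitem{ALN25} V.~Apostolov, A.~Lahdili and Y.~Nitta, \emph{Mabuchi K\"ahler solitons versus extremal K\"ahler metrics and beyond}, arXiv:2407.01871.

\bibitem{BBJ21} R.~Berman, S.~Boucksom and M.~Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).

\bibitem{BDL20} R.~Berman, T.~Darvas and C.~H.~Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{BLX22} H.~Blum, Y.~Liu and C.~Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).

\bibitem{BLXZ23} H.~Blum, Y.~Liu, C.~Xu and Z.~Zhuang, \emph{The existence of the K\"ahler--Ricci soliton degeneration}, Forum Math. Pi 11 (2023).

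\bibitem{BC11} S.~Boucksom and H.~Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).

\bibitem{BHJ17} S.~Boucksom, T.~Hisamoto and M.~Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

\bibitem{BJ22} S.~Boucksom and M.~Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. 31 (2022).

\bibitem{BJ23} S.~Boucksom and M.~Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, arXiv:2206.09492.

\bibitem{BJ25} S.~Boucksom and M.~Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

\bibitem{DJ23} T.~Delcroix and S.~Jubert, \emph{An effective weighted K-stability condition for polytopes and semisimple principal toric fibrations}, Ann. H. Lebesgue 6 (2023).

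\bibitem{Der15} R.~Dervan, \emph{Alpha invariants and K-stability for general polarizations of Fano varieties}, Int. Math. Res. Not. (2015).

\bibitem{DL23} R.~Dervan and E.~Legendre, \emph{Valuative stability of polarised varieties}, arXiv:2010.04023.

\bibitem{DJL} E.~Di~Nezza, S.~Jubert and A.~Lahdili, \emph{Weighted cscK metrics (I): a priori estimates} and \emph{(II): the continuity method}, preprints, 2024 and 2025.

\bibitem{Eke74} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).

\bibitem{Fuj19} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem{HL23} J.~Han and C.~Li, \emph{On the Yau--Tian--Donaldson conjecture for generalized K\"ahler--Ricci soliton equations}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{HanLiu} J.~Han and Y.~Liu, \emph{On the existence of weighted-cscK metrics}, preprint, 2024.

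\bibitem{HN24} T.~Hisamoto and S.~Nakamura, \emph{Continuity method for the Mabuchi soliton on the extremal Fano manifolds}, arXiv:2409.00886.

\bibitem{JP26} S.~Jubert and C.-M.~Pan, \emph{Extremal Sasaki manifolds and weighted K-stability}, arXiv:2610.10216.

\bibitem{Lah19} A.~Lahdili, \emph{K\"ahler metrics with constant weighted scalar curvature and weighted K-stability}, Proc. Lond. Math. Soc. 119 (2019).

\bibitem{Li17} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).

\bibitem{LX14} C.~Li and C.~Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. 180 (2014).

\bibitem{LX18} C.~Li and C.~Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).

\bibitem{Liu26} J.~Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, preprint, 2026.

\bibitem{LXZ22} Y.~Liu, C.~Xu and Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).

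\bibitem{Nak26} S.~Nakamura, \emph{Soliton-type metrics associated with weighted constant scalar curvature K\"ahler metrics on Fano manifolds}, arXiv:2602.06306.

\bibitem{Surf26} \emph{Noncollapsed cscK surfaces and K-stability via special test configurations}, arXiv:2612.23416.

\bibitem{Tru26} A.~Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S.~Boucksom, arXiv:2605.30063.

\bibitem{Wan24} L.~Wang, \emph{A valuative criterion of K-polystability}, arXiv:2406.06176.

\bibitem{ZZ08} B.~Zhou and X.~Zhu, \emph{Relative K-stability and modified K-energy on toric manifolds}, Adv. Math. 219 (2008).

\end{thebibliography}

\end{document}
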